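\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Rd}{\mathbb R^d}
\newcommand{\Td}{\mathbb T^d}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\Linf}{L^\infty}
\newcommand{\Cw}{\mathcal C^{\omega}_k}
\newcommand{\wt}{(1+|\xi|)^{-k}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1:}\ }
\newcommand{\rem}[1]{\medskip\noindent Remark#1:\ }
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}
\title{Global strong solutions of the periodic\\ Vlasov-Monge-Amp\`ere system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Vlasov-Monge-Amp\`ere system on the flat torus, Brenier and Loeper
obtained global weak solutions and local strong solutions. We prove, in every
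dimension, that a strong solution persists as long as its macroscopic density
does not vanish. In particular, positive Dini continuous data with suitable
decay in velocity generate global strong solutions, with no smallness or
symmetry assumption. These solutions are unique among all weak solutions, and
they are smooth if the data are. Some condition excluding vacuum is necessary:
there are data covered by the local theorem of Brenier and Loeper for which the
gradient of the force blows up in finite time in dimension $d\ge3$, and the
gradient of the solution itself in dimension $d\ge6$.
\end{abstract}

\section{Introduction}

On the torus $\Td=\Rd/\Zd$, the Vlasov-Monge-Amp\`ere ($VMA$) system reads
\begin{align}
&\partial_t f+\xi\cdot\nabla_x f
+\frac{\nabla\Psi-x}{\epsilon^2}\cdot\nabla_\xi f=0,\label{vlasov}\\
&\det D^2\Psi=\rho,\qquad \rho(t,x)=\int_{\Rd}f(t,x,\xi)\,d\xi.\label{monge}
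\end{align}
The unknown $f(t,x,\xi)\ge0$ is a probability density of particles with
position $x\in\Td$ and velocity $\xi\in\Rd$. The potential $\Psi(t,\cdot)$ is
convex, $\Psi-|x|^2/2$ is periodic, and $\epsilon>0$ is a parameter. Brenier
and Loeper \cite{BL} arrived at this system by penalizing the incompressibility
constraint in Arnold's description of a perfect fluid, and they proved that it
approximates the Euler equations as $\epsilon\to0$. Linearizing the determinant
gives the Vlasov-Poisson system, whose smooth solutions are global in dimension
three (\cite{Pf}, \cite{LP}, and \cite{BR} for the torus).

The Cauchy theory of \cite{BL} consists of two theorems. Weak solutions exist
for all time (Theorem 3.1 there, which also holds on the torus), and their
uniqueness is left open. If the initial datum $f_0$ is Lipschitz and compactly
supported, with macroscopic density $\rho_0>0$, a Lipschitz solution exists for
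a short time (Theorem 4.5 there). The restriction on time comes from a loop in
the estimates: $\nabla\rho$ is bounded by an exponential of $D^2\Psi$, and
$D^2\Psi$ by a nonlinear function of $\nabla\rho$.

To our knowledge this restriction has not been removed for any $d\ge2$. The
closest result is that of Baradat, Ertzbischoff and Han-Kwan
\cite[Section 3.4]{BEH}, who prove local well-posedness for data that may be
measures in $\xi$, when the density is close to $1$. For the monokinetic
version of the system, Loeper \cite{L1} studied strong solutions in the limit
$\epsilon\to0$, Tadmor and Tan \cite{TT} found the threshold for global
regularity in radial symmetry, and Liu and Luo \cite{LL} solved a free boundary
problem locally in time.

We obtain the following results, for every $\epsilon>0$.
\begin{itemize}
\item In any dimension, positive Dini continuous data with suitable decay in
$\xi$ give \emph{global} strong solutions. No smallness is required, and
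smoothness is propagated.
\item If only $\rho_0$ is assumed positive, as in \cite{BL}, the solution
stays strong until the first time at which $\rho$ vanishes somewhere.
\item As long as it exists, the strong solution is the only weak solution.
\item At the first vacuum time, $D^2\Psi$ can blow up if $d\ge3$, and
$\nabla f$ can blow up if $d\ge6$. Thus \cite[Theorem 4.5]{BL} cannot be made
global under its own hypotheses.
\end{itemize}
The non-periodic problem and uniqueness for merely bounded data are not treated
here.

The loop is broken by an estimate on the modulus of continuity of $\rho$ that
uses no upper bound on $D^2\Psi$. Since $\Psi$ is convex, trajectories leaving
one point with different velocities spread at least as fast as those of a
harmonic oscillator. For times of order $\epsilon$, the map from initial
velocity to final position is therefore expanding. Since the force is bounded,
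this map has only a bounded volume to expand into, so its oscillation is small
on average. An average in $\xi$ is all that is needed to control $\rho$.

Two classical ideas lie behind this argument. The spreading of trajectories is
the Sturm-Rauch comparison principle, and the map from velocity to position is
the basic tool of Bardos and Degond \cite{BD} for small solutions of the
Vlasov-Poisson system. Our estimate may also be compared with the logarithmic
estimates of Crippa and De Lellis \cite{CDL} for flows of Sobolev fields. It is
of H\"older type, and holds on every fiber $\{x\}\times\Rd$.

Section 2 collects the known results that we use. Section 3 contains the
estimate on $\rho$, and section 4 the statement and proof of the main result,
Theorem \ref{main}. The singular solutions are built in section 5, and one
technical lemma is proved in the appendix.

\section{The periodic Vlasov-Monge-Amp\`ere system}

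Functions on $\Td$ are identified with periodic functions on $\Rd$. We write
$z=(x,\xi)$, $B_R$ for the open ball of radius $R$ centered at $0$, and
$$F=\sqrt d/2.$$
If $f$ solves the system with parameter $\epsilon$, then
$\epsilon^{-d}f(\epsilon t,x,\xi/\epsilon)$ solves it with parameter $1$.
\emph{We take $\epsilon=1$ in all proofs.}

\subsection{Polar factorization and its regularity}

The next theorem gives the meaning of (\ref{monge}). It comes from \cite{Br},
\cite{Co}, \cite{Mc}; see also \cite[Section 4.1]{BL}.

\begin{theo}\label{polar}
Let $\rho$ be a probability density on $\Td$. Up to a constant, there is a
unique convex function $\Phi[\rho]$ such that $\Phi[\rho]-|y|^2/2$ is periodic
and $\nabla\Phi[\rho]$ pushes the Lebesgue measure of $\Td$ forward to $\rho$.
Let $\Psi[\rho]$ be its Legendre transform. Then $\Psi[\rho]-|x|^2/2$ is
periodic, $\nabla\Psi[\rho]$ pushes $\rho$ forward to the Lebesgue measure, and
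$$E[\rho](x)=\nabla\Psi[\rho](x)-x$$
satisfies $|E[\rho]|\le F$. If $\rho_n\to\rho$ weakly, then
$E[\rho_n]\to E[\rho]$ almost everywhere.
\end{theo}
(The last assertion follows from uniqueness and the compactness of locally
bounded families of convex functions.)

We also need the regularity theory of Caffarelli \cite{Ca1}, \cite{Ca2}, and
its extension to Dini continuous densities by Wang (see \cite{JW}). For the
periodic statements, see \cite{Co}, \cite[Theorem 4.4]{BL} and
\cite[Corollary 3.2]{L2}.

\begin{theo}\label{reg}
Let $\rho$ be a probability density on $\Td$ with $0<m\le\rho\le M$.
\begin{enumerate}
\item[(a)] If $\rho$ has a modulus of continuity $w$ with
$\int_0^1w(r)\,dr/r<\infty$, then $\Psi[\rho]\in C^2$ and
$\|D^2\Psi[\rho]\|_{\Linf}\le C(d,m,M,w)$.
\item[(b)] If $\rho\in C^{n,\alpha}$, with $n\ge0$ and $0<\alpha<1$, then
$\|D^2\Psi[\rho]\|_{C^{n,\alpha}}$ is bounded in terms of $d,n,\alpha,m$ and
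$\|\rho\|_{C^{n,\alpha}}$.
\end{enumerate}
\end{theo}

\subsection{Weak solutions and classes of data}

\begin{defi}\label{weak}
A weak solution is a narrowly continuous curve $t\mapsto f(t)$ of probability
measures on $\Td\times\Rd$, whose spatial marginals $\rho(t)$ are absolutely
continuous, and which satisfies (\ref{vlasov}) in the sense of distributions
with $\Psi(t,\cdot)=\Psi[\rho(t)]$.
\end{defi}
This class contains the periodic weak solutions of \cite{BL}. We shall use the
superposition principle \cite[Theorem 3.4]{AC}: a narrowly continuous curve of
probability measures that solves a continuity equation, with a Borel field of
at most linear growth, is the family of time marginals of a random integral
curve of that field. It applies on $\Td\times\Rd$ after embedding $\Td$ in
$\R^{2d}$. In particular, if the field is Lipschitz, the solution is the image
of its initial value under the flow.

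\begin{defi}
A Dini modulus is a concave nondecreasing function $\omega\not\equiv0$ on
$[0,\infty[$ with $\omega(0)=0$ and $\int_0^1\omega(r)\,dr/r<\infty$. A function
$u$ on $\Td\times\Rd$ belongs to $\Cw$ if, for some constant $A$,
$$|u(z)|\le A\wt,\qquad |u(z)-u(z')|\le A\wt\,\omega(|z-z'|)$$
whenever $|\xi-\xi'|\le1$. The least such $A$ is the norm of $u$. For
$0<\alpha<1$, we write $u\in\mathcal C_k^{n,\alpha}$ if the derivatives of $u$
of orders $0,\dots,n$ belong to $\Cw$ with $\omega(r)=r^\alpha$.
\end{defi}
By subdividing a segment, the second inequality extends to $|\xi-\xi'|\le R$ at
the cost of a factor $C(R,k)$. The data of \cite[Theorem 4.5]{BL} belong to
$\Cw$ for $\omega(r)=r$ and every $k$.

\section{Continuity of the macroscopic density}

In this section the force is given and the equation is linear.

\begin{defi}
A measurable field $E:[0,1]\times\Td\to\Rd$ is admissible if it is Lipschitz in
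$x$, uniformly in $t$, and if for all $t$ and all $x,y\in\Rd$
\begin{equation}\label{adm}
|E(t,x)|\le F,\qquad (E(t,x)-E(t,y))\cdot(x-y)\ge-|x-y|^2.
\end{equation}
\end{defi}
We denote by $Z(\sigma;t,z)=(X,\Xi)(\sigma;t,z)\in\R^{2d}$ the value at time
$\sigma$ of the solution of $\dot X=\Xi$, $\dot\Xi=E(\sigma,X)$ that equals $z$
at time $t$. This flow preserves the Lebesgue measure. The Lipschitz assumption
serves only to define it: the Lipschitz constant does not enter the following
estimates.

\begin{theo}\label{linear}
Let $E$ be admissible, $t\in[0,1]$ and $|x-x'|\le1$. For every unit cube
$Q\subset\Rd$,
\begin{equation}\label{fiber}
\int_Q|Z(0;t,x,\xi)-Z(0;t,x',\xi)|\,d\xi\le C(d)\,|x-x'|^{1/4}.
\end{equation}
If $f_0\in\Cw$ with $k>d$, the macroscopic density of
$f(t,z)=f_0(Z(0;t,z))$ satisfies
\begin{equation}\label{modulus}
|\rho(t,x)-\rho(t,x')|\le C(d,k)\,\|f_0\|_{\Cw}\,\omega(|x-x'|^{1/4}).
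\end{equation}
\end{theo}

\subsection{Comparison of trajectories}

\begin{lemme}\label{sturm}
Let $E$ be admissible, $0<t\le1$, and let $D$ be the difference of two
solutions of $\ddot Y=E(\sigma,Y)$ on $[0,t]$.
\begin{enumerate}
\item[(a)] If $D(0)=0$, then $\|D\|_{\Linf}=|D(t)|\ge|\dot D(0)|\sin t$.
\item[(b)] If $D(t)=0$, then $\|D\|_{\Linf}=|D(0)|$.
\item[(c)] For $0<\ell\le t$, we have
$\|\dot D\|_{\Linf}\le2\|D\|_{\Linf}/\ell+F\ell$.
\end{enumerate}
\end{lemme}
\pf{Proof} (a) If $\dot D(0)=0$, then $D\equiv0$. Otherwise let $]0,\sigma_1[$
be the largest interval of this form in $]0,t[$ on which $u=|D|$ is positive.
Almost everywhere on it, (\ref{adm}) gives
$$\ddot u=\frac{|\dot D|^2-\dot u^2+D\cdot\ddot D}{u}\ge-u.$$
The function $W=\dot u\sin\sigma-u\cos\sigma$ tends to $0$ at $\sigma=0$, and
$\dot W=(\ddot u+u)\sin\sigma\ge0$. Hence $u/\sin\sigma$ is nondecreasing, and
its limit at $0$ is $|\dot D(0)|$. It follows that $u(\sigma_1)>0$, so
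$\sigma_1=t$. Since the sine increases on $[0,1]$, so does $u$.

(b) Reverse time in (a); this preserves (\ref{adm}).

(c) This is Landau's inequality. Since $|\ddot D|\le2F$, on any subinterval of
length $\ell$ the function $\dot D$ differs from its mean by at most $F\ell$.
The norm of that mean is at most $2\|D\|_{\Linf}/\ell$.
\fin

\subsection{Oscillation of expanding maps}

\begin{lemme}\label{osc}
Let $P:\Rd\to\Rd$ be continuous, with
$$|P(v)-P(v')|\ge\tfrac12|v-v'|,\qquad |P(v)-v|\le F$$
for all $v,v'$. Then $P$ is a homeomorphism of $\Rd$. Moreover, for $r>0$, the
function $o_r(v)=\max_{|v'-v|\le r}|P(v')-P(v)|$ satisfies, on every unit cube
$Q$,
$$\int_Qo_r(v)\,dv\le4^d\,|B_{\sqrt d+2r+F}|\;r.$$
\end{lemme}
\pf{Proof} Given $p\in\Rd$, the map $v\mapsto p+v-P(v)$ sends the closed ball
of center $p$ and radius $F$ into itself. By Brouwer's theorem it has a fixed
point, so $P$ is onto. Its inverse is $2$-Lipschitz.

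Fix $v$. The set $P(v+\overline B_r)$ is connected, so it contains points $q_j$
with $|q_j-P(v)|=jr$ for $j=0,\dots,\lfloor o_r(v)/r\rfloor$. The balls
$q_j+B_{r/2}$ are disjoint. They lie in $P(v+B_{2r})$ because $P^{-1}$ is
$2$-Lipschitz. In terms of the measure $\mu(A)=|P(A)|$, we obtain
$$\frac{o_r(v)}r\,|B_{r/2}|\le\mu(v+B_{2r}).$$
By Fubini's theorem, the integral of the right hand side over $Q$ is at most
$|B_{2r}|\,\mu(Q+B_{2r})$. Finally, $P(Q+B_{2r})$ is contained in a ball of
radius $\sqrt d+2r+F$.
\fin

\subsection{Proof of Theorem \ref{linear}}

We may assume $t>0$ and $h=|x-x'|>0$. For $0\le\sigma\le t$, set
$Y(\sigma;x,v)=X(t-\sigma;t,x,-v)$. This is the trajectory starting from
$(x,v)$ for the field $E(t-\sigma,\cdot)$, which also satisfies (\ref{adm}).
Let
$$D_v=Y(\cdot\,;x',v)-Y(\cdot\,;x,v).$$
To prove (\ref{fiber}), it is enough to show that, for every unit cube $Q$,
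\begin{equation}\label{goal}
\int_Q\big(\|D_v\|_{\Linf}+\|\dot D_v\|_{\Linf}\big)\,dv\le Ch^{1/4}.
\end{equation}
If $t\le\sqrt h$, the bound on the force gives $|\dot D_v|\le2F\sqrt h$ and
$|D_v|\le(1+F)h$, and we are done. Assume from now on that $\sqrt h\le t$.

The map
$$P(v)=\frac{Y(t;x,v)-x}{t}$$
satisfies $|P(v)-v|\le Ft/2$. By Lemma \ref{sturm}(a) and $\sin t\ge t/2$, it
meets the assumptions of Lemma \ref{osc}. In particular it is onto. Given $v$,
we can therefore choose $v^*$ such that $Y(t;x,v^*)=Y(t;x',v)$. We split
$D_v=D^1+D^2$, with
$$D^1=Y(\cdot\,;x',v)-Y(\cdot\,;x,v^*),\qquad
D^2=Y(\cdot\,;x,v^*)-Y(\cdot\,;x,v).$$
Since $D^1(t)=0$, Lemma \ref{sturm}(b) gives $\|D^1\|_{\Linf}=h$. Part (c), with
$\ell=\sqrt h$, then gives
$$|v-v^*|=|\dot D^1(0)|\le r,\qquad\text{where } r=(2+F)\sqrt h.$$
Since $D^2(0)=0$, part (a) gives
$\|D^2\|_{\Linf}=t\,|P(v^*)-P(v)|\le t\,o_r(v)$. Lemma \ref{osc} now yields
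$$\int_Q\|D_v\|_{\Linf}\,dv\le h+Ct\sqrt h\le Ct\sqrt h.$$
Applying part (c) to $D_v$ with $\ell=th^{1/4}$, and integrating in $v$, we get
(\ref{goal}).

To prove (\ref{modulus}), write $Z=Z(0;t,x,\xi)$ and $Z'=Z(0;t,x',\xi)$. Their
velocity components are within $F$ of $\xi$. Let $Q_j=j+[0,1]^d$ for $j\in\Zd$.
By Jensen's inequality,
\begin{align*}
|\rho(t,x)-\rho(t,x')|
&\le C\|f_0\|_{\Cw}\sum_j(1+|j|)^{-k}\int_{Q_j}\omega(|Z-Z'|)\,d\xi\\
&\le C\|f_0\|_{\Cw}\sum_j(1+|j|)^{-k}\,\omega(Ch^{1/4}).
\end{align*}
The series converges since $k>d$, and concavity gives
$\omega(Ch^{1/4})\le C\omega(h^{1/4})$ for $C\ge1$.
\fin

\section{Global strong solutions}

We can now state our main result.

\begin{theo}\label{main}
Let $d\ge1$, $\epsilon>0$, $k>d$, and let $\omega$ be a Dini modulus. Let
$f_0\in\Cw$ be a probability density with $\rho_0>0$ on $\Td$. There exist
$T^*\in\,]0,+\infty]$ and a weak solution $f$ of
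(\ref{vlasov},\,\ref{monge}) on $[0,T^*[$, with $f(0)=f_0$, such that:
\begin{enumerate}
\item[(i)] If $f_0>0$ everywhere, then $T^*=+\infty$. More generally, if
$f_0>0$ on $\Td\times(\xi_0+B_R)$ for some $\xi_0$, then
$T^*\ge2\epsilon^2R/\sqrt d$.
\item[(ii)] For $T<T^*$, the density $\rho$ is continuous and positive on
$[0,T]\times\Td$. For $t\le T$, the potential $\Psi(t,\cdot)$ is $C^2$ with
uniformly bounded Hessian, $f$ is constant along characteristics, and $f(t)$
stays bounded in $\Cw$.
\item[(iii)] If $T^*<+\infty$, then $\rho$ extends continuously to
$[0,T^*]\times\Td$ and $\rho(T^*,\cdot)$ vanishes at some point.
\item[(iv)] For $T<T^*$ there is $C_T$ such that every weak solution $\tilde f$
on $[0,T]$ satisfies
$$W_2(f(t),\tilde f(t))\le C_T\,W_2(f_0,\tilde f(0)),\qquad 0\le t\le T,$$
where $W_2\in[0,+\infty]$ is the quadratic Wasserstein distance. In particular
$f$ is the only weak solution with initial datum $f_0$.
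\item[(v)] If $f_0\in\mathcal C_k^{n,\alpha}$, then on $[0,T]$, $T<T^*$, $f(t)$
stays bounded in $\mathcal C_k^{n,\alpha}$ and $D^2\Psi(t,\cdot)$ in
$C^{n,\alpha}$. If $f_0$ is smooth and rapidly decreasing in $\xi$ together
with all its derivatives, then $f\in C^\infty([0,T^*[\,\times\Td\times\Rd)$.
\end{enumerate}
\end{theo}

\rem{ 1} For $\omega(r)=r$, (ii) gives $|\nabla_zf|\le C\wt$, and the equation
then bounds $\partial_tf$. Thus $f\in W^{1,\infty}([0,T]\times\Td\times\Rd)$ for
all $T<T^*$, and Theorem \ref{main} contains \cite[Theorem 4.5]{BL}. The lower
bound on $T^*$ in (i) involves no norm of $f_0$.

\rem{ 2} Let $v_0$ be a smooth divergence-free field on $\Td$. The data
$$f_0=(2\pi\epsilon^2)^{-d/2}\exp\big(-|\xi-v_0(x)|^2/(2\epsilon^2)\big)$$
are well prepared in the sense of \cite[Theorem 5.1]{BL}. The corresponding
approximations of the Euler equations are now known to be unique and smooth for
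all time, for each $\epsilon>0$.

\pf{Proof of Theorem \ref{main}} We first build a solution satisfying
(\ref{modulus}) on a time interval of length one, whatever the size of the
datum, and then iterate. Uniqueness and higher regularity come last.

\subsection{Construction on a unit time interval}

\begin{lemme}\label{unit}
Let $f_0\in\Cw$ be a probability density, with $k>d$. There is a weak solution
on $[0,1]$ with datum $f_0$ whose density $\rho$ is continuous on
$[0,1]\times\Td$ and satisfies (\ref{modulus}).
\end{lemme}
\pf{Proof} We use the time discretization of \cite{BL}. Let $\theta_n\ge0$ be a
smooth radial mollifier supported in $B_{1/n}$. Define successively, for
$j/n\le t<(j+1)/n$,
\begin{equation}\label{scheme}
E_n(t)=\theta_n*E[\rho_n(j/n)],\qquad f_n(t,z)=f_0(Z_n(0;t,z)),
\end{equation}
where $Z_n$ is the flow of $E_n$ and $\rho_n=\int f_n\,d\xi$. Since $E_n+x$ is
the gradient of a convex function, $E_n$ is admissible. Therefore
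$0\le f_n\le C\wt$, and $\rho_n$ satisfies (\ref{modulus}).

For $\phi\in C^1_c(\Td\times\Rd)$, the functions $t\mapsto\int\phi f_n(t)$ are
Lipschitz uniformly in $n$. By Ascoli's theorem and the pointwise bound on
$f_n$, a subsequence converges weakly in $L^1$, uniformly in $t$, to a weakly
continuous curve $f$ of probability densities. The $\rho_n$ then converge in
the same sense. As they are equicontinuous in $x$, uniformly in $t$, they
converge uniformly on $[0,1]\times\Td$. The limit $\rho$ is thus continuous and
satisfies (\ref{modulus}).

By Theorem \ref{polar}, $E_n(t)\to E[\rho(t)]$ in $L^1(\Td)$ for each $t$. This
allows us to pass to the limit in the product $E_nf_n$.
\fin

\subsection{Continuation of the solution}

Suppose that a solution satisfying (ii) has been built on $[0,j]$, for some
integer $j\ge0$. Then $f(j)\in\Cw$ and $\rho(j)>0$. Lemma \ref{unit} extends the
solution to $[j,j+1]$. On this interval $\rho$ is continuous and has the
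spatial modulus $C\omega(r^{1/4})$, which satisfies
$$\int_0^1\omega(r^{1/4})\,\frac{dr}r=4\int_0^1\omega(r)\,\frac{dr}r<\infty.$$
Let $T\le j+1$ be such that $\rho>0$ on $[j,T]\times\Td$. By Theorem
\ref{reg}(a), $D^2\Psi$ is bounded there. The force is thus Lipschitz, and
$f(t,z)=f(j,Z(j;t,z))$ for $j\le t\le T$. The maps $Z(j;t,\cdot)$ are uniformly
Lipschitz and change velocities by at most $F$, so $f(t)$ stays bounded in
$\Cw$.

If $\rho$ does not vanish on $[j,j+1]\times\Td$, we take $T=j+1$ and repeat the
argument. Otherwise we stop, and call $T^*\in\,]j,j+1]$ the first time at which
$\rho$ vanishes. If we never stop, we set $T^*=+\infty$. This proves (ii) and
(iii).

Now let $f_0>0$ on $\Td\times(\xi_0+B_R)$, and suppose that $T^*<R/F$. Choose
$\delta>0$ with $FT^*+\delta<R$. For $t<T^*$ and $|\xi-\xi_0|\le\delta$, the
point $Z(0;t,x,\xi)$ lies in the compact set
$\Td\times(\xi_0+\overline B_{FT^*+\delta})$, on which $f_0\ge c>0$. Hence
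$\rho\ge c|B_\delta|$ on $[0,T^*[\,\times\Td$, which contradicts (iii). Thus
$T^*\ge R/F$. Undoing the scaling gives $T^*\ge\epsilon^2R/F$, which is (i).

\subsection{Uniqueness and stability}

We compare trajectories in $L^2$, as Loeper \cite{L2} did for two H\"older
solutions of the semi-geostrophic system. The next lemma requires regularity of
only one of the two potentials. Estimates of this kind, and their proof through
the Fenchel inequality, are known (see \cite{Gi}, \cite{LN}, \cite{MBNW}); we
include the periodic version.

\begin{lemme}\label{stab}
Let $X_1,X_2$ be random points of $\Rd$ whose classes in $\Td$ have densities
$\rho_1,\rho_2$, with $X_1-X_2\in L^2$. Set $\Psi_i=\Psi[\rho_i]$, and assume
that $\nabla\Psi_1$ is $L$-Lipschitz. Then
$$\|\nabla\Psi_2(X_2)-\nabla\Psi_1(X_2)\|_{L^2}\le L\,\|X_1-X_2\|_{L^2}.$$
\end{lemme}
\pf{Proof} Let $Y_i=\nabla\Psi_i(X_i)$ and
$$G_i(x,y)=\Psi_i(x)+\Phi[\rho_i](y)-x\cdot y\ge0.$$
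The difference $G_1-G_2$ is the sum of a continuous periodic function of $x$
and one of $y$. Since $Y_1$ and $Y_2$ are both uniformly distributed modulo
$\Zd$,
$$\mathbb E\,(G_1-G_2)(X_2,Y_2)=\mathbb E\,(G_1-G_2)(X_2,Y_1).$$
Now $G_2(X_2,Y_2)=0$ and $G_2(X_2,Y_1)\ge0$. Therefore
\begin{align*}
\mathbb E\,G_1(X_2,Y_2)&\le\mathbb E\,G_1(X_2,Y_1)\\
&=\mathbb E\big[\Psi_1(X_2)-\Psi_1(X_1)-\nabla\Psi_1(X_1)\cdot(X_2-X_1)\big]\\
&\le\tfrac L2\,\mathbb E|X_1-X_2|^2.
\end{align*}
The lemma follows, because
\begin{align*}
G_1(x,y)&=\sup_{q}\big[q\cdot y-\Psi_1(x+q)+\Psi_1(x)\big]\\
&\ge\sup_q\big[q\cdot(y-\nabla\Psi_1(x))-\tfrac L2|q|^2\big]
=\tfrac1{2L}|y-\nabla\Psi_1(x)|^2.
\end{align*}
\fin

We prove (iv). Let $L\ge1$ bound $D^2\Psi$ on $[0,T]$, so that $E[\rho(t)]$ is
also $L$-Lipschitz. Take any coupling of $f_0$ and $\tilde f(0)$ with finite
quadratic cost. Using the superposition principle, we extend it to a pair of
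random characteristics $Z_i=(X_i,\Xi_i)$, $i=1,2$, whose laws at time $t$ are
$f(t)$ and $\tilde f(t)$. We lift them to $\R^{2d}$ in such a way that
$|X_1(0)-X_2(0)|$ is the distance on the torus.

The quantity $\Delta(t)=\|Z_1(t)-Z_2(t)\|_{L^2}$ is bounded on $[0,T]$, since
both forces are. Lemma \ref{stab} gives
$$\|E[\tilde\rho(t)](X_2)-E[\rho(t)](X_1)\|_{L^2}\le2L\|X_1-X_2\|_{L^2}.$$
Hence $\Delta(t)\le\Delta(0)+2L\int_0^t\Delta$, and
$\Delta(t)\le e^{2Lt}\Delta(0)$. It remains to take the infimum over the
initial couplings.

\subsection{Higher regularity}

Let $f_0\in\mathcal C^{n,\alpha}_k$ and $T<T^*$. Since the flow is Lipschitz,
$f(t)$ is bounded in $\mathcal C^{0,\alpha}_k$ on $[0,T]$. Suppose that it is
bounded in $\mathcal C^{j,\alpha}_k$ for some $j\le n$. Then $\rho(t)$ is
bounded in $C^{j,\alpha}$, and so is $D^2\Psi(t,\cdot)$ by Theorem
\ref{reg}(b). The variational equations of the flow then bound
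$\nabla_zZ(0;t,\cdot)$ in $C^{j,\alpha}(\Td\times\Rd)$. If $j<n$, the chain
rule bounds $f(t)$ in $\mathcal C^{j+1,\alpha}_k$. The first part of (v)
follows by induction.

For the regularity in time, consider the map
$u\mapsto\det(\mathbb I+D^2u)$ on functions $u\in C^{n+2,\alpha}(\Td)$ of mean
zero with $\mathbb I+D^2u>0$. Its differential
$$w\mapsto\nabla\cdot\big(\operatorname{cof}(\mathbb I+D^2u)\nabla w\big)$$
is, by Schauder theory, an isomorphism onto the functions of mean zero in
$C^{n,\alpha}$. The inverse function theorem shows that $\rho\mapsto E[\rho]$
is a smooth map from positive probability densities in $C^{n,\alpha}$ to
$C^{n+1,\alpha}$.

Let $f_0$ belong to all the spaces $\mathcal C^{n,\alpha}_k$. By
(\ref{vlasov}), $f$ is Lipschitz in time with values in each of them. If it is
$C^j$ in time with values in each of them, then $E[\rho]$ is $C^j$ in time with
values in each $C^{n,\alpha}$, and (\ref{vlasov}) shows that $f$ is $C^{j+1}$.
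The proof of Theorem \ref{main} is complete.
\fin

\section{Blow-up at the first vacuum time}

We now show that the time $T^*$ can be finite, and that regularity can really
be lost at that time.

\begin{theo}\label{blow}
Let $d\ge3$ and $\epsilon>0$. There is a compactly supported probability
density $f_0\in W^{1,\infty}(\Td\times\Rd)$, with $\rho_0>0$, for which
$T^*<+\infty$ and
$$\lim_{t\to T^*}\|D^2\Psi(t,\cdot)\|_{\Linf}=+\infty.$$
If $d\ge6$, it can be chosen so that, in addition,
$$\limsup_{t\to T^*}\|\nabla_zf(t)\|_{\Linf}=+\infty.$$
In that case no weak solution with datum $f_0$ belongs to
$W^{1,\infty}([0,T^*]\times\Td\times\Rd)$.
\end{theo}

\rem{} Any convex combination of $f_0$ with a Maxwellian of positive weight
gives a global strong solution, by Theorem \ref{main}. We do not know whether
$\nabla_zf$ can blow up when $2\le d\le5$.

\pf{Proof of Theorem \ref{blow}} We prescribe the singular state at time $0$,
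show that the solution is Lipschitz with positive density at a later time
$t_1$, and then reverse time. The singular state contains thin spherical shells
that accumulate at a vacuum point. We work in dimension $N=3$ or $N=5$, and add
the remaining variables at the end.

\subsection{A radial solution}

Identify $\T^N$ with $[-\frac12,\frac12[^N$, and set $\kappa=6$ if $N=3$,
$\kappa=29$ if $N=5$. Let $g$ be a smooth radial probability density on $\R^N$
with $\{g>0\}=B_3$. Let $\chi\in C_c^\infty(]-1,1[)$, with $0\le\chi\le1$ and
$\chi=1$ on $[-\frac12,\frac12]$. For $r\in\{r_0,r_0/2,r_0/4,\dots\}$, with
$r_0$ small, define
\begin{align*}
b_r(x,\xi)&=r^{7/2}\,\chi\Big(\frac{|x|-r}{r^{7/2}}\Big)\,g(\xi)
&&\text{if }N=3,\\
b_r(x,\xi)&=r^{8}\,\chi\Big(\frac{|x|^2-r^2}{r^{9}}\Big)
\chi\Big(\frac{x\cdot\xi}{r^{8}}\Big)\chi\Big(\frac{|\xi|^2-1}{r^{7}}\Big)
&&\text{if }N=5.
\end{align*}
These functions have disjoint supports, and the mass of $b_r$ is comparable to
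$r^{N+\kappa}$. (For $N=5$, the positions fill a volume of order $r^{12}$ and,
for each of them, the velocities fill a volume of order $r^{14}$.) We set
$$f_*(x,\xi)=a(|x|)\,g(\xi)+\sum_rb_r(x,\xi).$$
Here $a$ is smooth and positive on $]0,\infty[$, $a(\lambda)=\lambda^\kappa$
near $0$, $a=1$ on $[\frac18,\infty[$, and $a$ is adjusted so that $f_*$ has
mass one. The function $f_*$ is Lipschitz, vanishes for $x=0$, and is smooth
elsewhere. It satisfies
\begin{equation}\label{star}
|\nabla_xf_*|\le C,\qquad|\nabla_\xi f_*|\le C|x|,\qquad
\int_{B_\lambda\times\R^N}f_*\le C\lambda^{N+\kappa}.
\end{equation}
From now on we write
$$s=|x|+t,$$
and $\bar\rho(t,x)$ denotes the mean of $\rho(t,\cdot)$ over $B_{|x|}$, with
$\bar\rho(t,0)=\rho(t,0)$.

\begin{lemme}\label{radial}
Let $t_1=1/100$. There is a weak solution $f$ on $[0,t_1]$, with $f(0)=f_*$,
supported in $\{|\xi|\le4\}$, with the following properties.
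\begin{enumerate}
\item[(a)] The density $\rho$ is continuous, radial in $B_{1/4}$, equal to $1$
outside, and $\rho\ge cs^\kappa$.
\item[(b)] The force $E=\nabla\Psi-x$ vanishes outside $B_{1/4}$. Inside,
\begin{equation}\label{rad}
\nabla\Psi=\bar\rho^{1/N}x,\qquad
|B_1|\,|\nabla\Psi(t,x)|^N=\int_{B_{|x|}}\rho(t,\cdot)\le Cs^{N+\kappa}.
\end{equation}
The matrix $D^2\Psi$ is continuous except at $(t,x)=(0,0)$. In $B_{1/4}$, its
tangential and radial eigenvalues are $\bar\rho^{1/N}$ and
$\rho\,\bar\rho^{1/N-1}$.
\item[(c)] For $t>0$, the map $Z(0;t,\cdot)$ is well defined and continuous,
and $f(t,z)=f_*(Z(0;t,z))$.
\end{enumerate}
\end{lemme}
We postpone the proof to the appendix.

At $t=0$ and $|x|=r$ we have $\bar\rho\le Cr^\kappa$, while $\rho\ge r^{7/2}$ if
$N=3$ and $\rho\ge cr^{22}$ if $N=5$. The radial eigenvalue is thus at least
$cr^{-1/2}$, respectively $cr^{-6/5}$. Since $D^2\Psi$ is continuous at these
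points and $r$ is arbitrarily small,
\begin{equation}\label{hessblow}
\lim_{t\to0}\|D^2\Psi(t,\cdot)\|_{\Linf}=+\infty.
\end{equation}

\subsection{Regularity at positive times}

\begin{lemme}\label{lip}
We have $|D^2\Psi(t,x)|\le Cs^{-6/5}$, and $f(t_1)$ is Lipschitz.
\end{lemme}
\pf{Proof} For the first claim it is enough to consider small $s$. Lemma
\ref{radial}(a) gives $\bar\rho\ge cs^\kappa$, so that
\begin{equation}\label{hess}
|D^2\Psi|\le C\big(1+\rho\,s^{\kappa/N-\kappa}\big).
\end{equation}
Let $f(t,x,\xi)>0$ and $(y,\eta)=Z(0;t,x,\xi)$. Between times $0$ and $t$ the
characteristic stays in $\overline B_{4s}$. If $N=3$, then
$f_*(y,\eta)\le C|y|^{7/2}$. Hence $\rho\le Cs^{7/2}$ and
$|D^2\Psi|\le Cs^{-1/2}$.

If $N=5$, then (\ref{rad}) gives $\ddot X+X=O(s^{34/5})$ along the
characteristic. By Duhamel's formula,
\begin{equation}\label{duh}
x=y\cos t+\eta\sin t+O(s^{44/5}),\qquad \eta=\zeta+O(s^{39/5}),
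\end{equation}
where $\zeta=x\sin t+\xi\cos t$. Suppose that $b_r(y,\eta)\ne0$ for some $r$.
Then $r\le Cs$, so $b_r(y,\eta)\le Cs^8$, $y\cdot\eta=O(s^8)$ and
$|\eta|^2=1+O(s^7)$. From (\ref{duh}) we deduce
$$|\zeta|^2=1+O(s^7),\qquad x\cdot\zeta=\sin t+O(s^8).$$
For small $s$ these relations force $|x|\ge cs$. The second one then confines
the component of $\zeta$ along $x$ to an interval of length $Cs^7$. For each
value of this component, the first one confines the orthogonal part to a subset
of $\R^4$ of measure at most $Cs^7$. For given $(t,x)$, the corresponding
velocities $\xi$ thus fill a volume at most $Cs^{14}$. The term $ag$
contributes $O(s^{29})$ to the density, so $\rho\le Cs^{22}$. By (\ref{hess}),
$|D^2\Psi|\le Cs^{-6/5}$.

We turn to $f(t_1)$. Let $U$ be the open set of those $z$ for which
$(y,\eta)=Z(0;t_1,z)$ satisfies $y\ne0$ in $\T^N$. The corresponding
characteristics avoid the singular point, so $Z(0;t_1,\cdot)$ is $C^1$ on $U$.
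To bound $\nabla_z f(t_1)$ there we may assume $|\eta|\le3$, since otherwise
$\nabla f_*(y,\eta)=0$. Then $s\ge(|y|+t)/5$ along the characteristic. The
matrix $J(t)=\nabla_zX(t;t_1,z)$ solves $\ddot J=\nabla_xE\,J$, so
$$|J(t)|\le C+C\int_t^{t_1}(\sigma-t)(|y|+\sigma)^{-6/5}|J(\sigma)|\,d\sigma.$$
The kernel is at most $\sigma^{-1/5}$, and Gronwall's lemma gives $|J|\le C$.
Consequently
$$|\dot J(0)|\le C+C\int_0^{t_1}(|y|+\sigma)^{-6/5}d\sigma\le C|y|^{-1/5}.$$
By (\ref{star}), $|\nabla_zf(t_1,z)|\le C|J(0)|+C|y|\,|\dot J(0)|\le C$ on $U$.
As $f(t_1)$ is continuous and vanishes outside $U$, it is Lipschitz.
\fin

\subsection{Stretching across the shells}

\begin{lemme}\label{shear}
If $N=5$, then
$$\Lambda=\sup\big\{|\nabla_zZ(t_1;t,z)|:\ 0<t\le t_1,\ f(t,z)>0\big\}=+\infty.$$
\end{lemme}
\pf{Proof} Take a shell with $r$ small, and let $0\le t\le r$. By (\ref{duh}),
a characteristic starting from $|y|\le2r$, $|\eta|\le2$ satisfies
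$$|X(t)|^2=|y|^2\cos^2t+2\,y\cdot\eta\,\sin t\cos t+|\eta|^2\sin^2t
+O(r^{49/5}).$$
Set $R(t)^2=r^2\cos^2t+\sin^2t$. The characteristics starting in the support of
$b_r$ satisfy $\big||X|^2-R^2\big|\le5r^9$. Those starting from the two points
$z_\pm=((r\pm4r^8)e_1,e_2)$ satisfy
$$|X_\pm|^2=R^2\pm8r^9+o(r^9).$$
All the mass of $b_r$ therefore stays between the radii $|X_-|$ and $|X_+|$.

Let $m_\pm=|\nabla\Psi(t,X_\pm)|$. By (\ref{rad}), $m_+^5-m_-^5\ge cr^{34}$ and
$m_\pm\le Cr^{34/5}$. Hence $m_+-m_-\ge cr^{34/5}$. Let
$\nu_\pm=X_\pm/|X_\pm|$. By (\ref{duh}), we have $X_+-X_-=O(r^8)$,
$\nu_+-\nu_-=O(r^7)$ and $e_1\cdot\nu_+\ge1/2$. Since
$\ddot X_\pm=m_\pm\nu_\pm-X_\pm$, we obtain
$$e_1\cdot(\ddot X_+-\ddot X_-)\ge cr^{34/5}-Cr^8.$$
At time $r$, the two velocities thus differ by at least $cr^{39/5}$, whereas
$|z_+-z_-|=8r^8$. So there is a point $z_r$ of the segment $[z_-,z_+]$ with
\begin{equation}\label{big}
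|\nabla_zZ(r;0,z_r)|\ge cr^{-1/5}.
\end{equation}

Note that $f_*(z_r)>0$. If $\Lambda$ were finite, the $10\times10$ matrices
$M(t)=(\nabla_zZ)(t_1;t,Z(t;0,z_r))$ would have operator norm at most $\Lambda$
for $t>0$, and also for $t=0$ by continuity. They have determinant one, so
$\nabla_zZ(r;0,z_r)=M(r)^{-1}M(0)$ would have norm at most $\Lambda^{10}$. This
contradicts (\ref{big}) as $r\to0$.
\fin

\subsection{End of the proof of Theorem \ref{blow}}

To convert this stretching into growth of $\nabla_zf$, we let an extra velocity
variable carry a passive scalar, as in the classical two-and-a-half
dimensional solutions of the Euler equations.

Let $N=5$. Let $\mathcal B$ be the Banach space of $C^1$ functions $q$ on
$\T^5\times\R^5$ such that $|q|\le Af(t_1)$ for some $A\ge0$, with norm
$\|\nabla q\|_{\Linf}+\inf A$. If $t>0$ and $f(t,z)>0$, the linear map
$$q\mapsto\nabla_z\big[q(Z(t_1;t,z))\big]$$
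is continuous on $\mathcal B$, and its norm is at least
$c|\nabla_zZ(t_1;t,z)|$. To see this, note that $f(t_1)$ is positive near
$z'=Z(t_1;t,z)$, and test with $q=\delta\,\phi((\cdot-z')/\delta)$, where
$\delta$ is small and $\phi$ runs over the rotations of a fixed bump function
with $|\nabla\phi(0)|=1$.

By Lemma \ref{shear} and the Banach-Steinhaus theorem, there is
$q\in\mathcal B$, which we normalize by $|q|\le f(t_1)$, such that
$p(t,z)=q(Z(t_1;t,z))$ has unbounded gradient for $t\in\,]0,t_1]$. Since the
flow is uniformly Lipschitz on each interval $[\delta,t_1]$,
\begin{equation}\label{pblow}
\limsup_{t\to0}\|\nabla_zp(t)\|_{\Linf}=+\infty.
\end{equation}
Moreover $|p|\le f$, and $p$ solves the same linear equation as $f$.

Now take $N=5$ if $d\ge6$, and $N=3$ with $p=0$ if $3\le d\le5$. Write
$x=(x',x'')$ and $\xi=(\xi',\xi'')$, with $x'\in\T^N$ and $\xi'\in\R^N$. Let
$g_\pm$ be smooth probability densities on $\R^{d-N}$ with disjoint compact
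supports ($g_\pm=1$ if $d=3$). For $0\le t<t_1$, define
$$\hat f(t,x,\xi)=\frac12\sum_\pm\,(f\pm p)(t_1-t,x',-\xi')\,g_\pm(\xi'')\ge0.$$
Its macroscopic density is $\rho(t_1-t,x')$, and the associated potential is
$\Psi(t_1-t,x')+|x''|^2/2$. Hence $\hat f$ solves the $VMA$ system on $\Td$.

By Lemma \ref{lip}, $f_0=\hat f(0)$ is Lipschitz, and it has compact support.
The density of $\hat f$ is continuous, positive for $t<t_1$, and tends to $0$
at $x'=0$ as $t\to t_1$. By parts (ii)--(iv) of Theorem \ref{main}, $\hat f$ is
the solution given by that theorem, $T^*=t_1$, and every weak solution with
datum $f_0$ coincides with $\hat f$ before $T^*$.

The blow-up of the Hessian is (\ref{hessblow}). If $d\ge6$, a bound on
$\nabla_z\hat f$ near $T^*$ would bound both $\nabla_z(f+p)$ and
$\nabla_z(f-p)$ near $t=0$, in contradiction with (\ref{pblow}).
\fin

\section{Appendix}

\subsection*{Radial solutions on the torus}

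\pf{Proof of Lemma \ref{radial}} Let $\rho$ be a continuous probability density
on $\T^N$, radial in a ball $B_R$ with $R\le1/4$, and equal to $1$ outside. Its
mean over $B_R$ is then $1$. Consider the map equal to $\bar\rho^{1/N}x$ in
$B_R$ and to $x$ in the rest of the cell, extended so as to commute with
integer translations. It is continuous and pushes $\rho$ forward to the
Lebesgue measure. It is the gradient of a convex function, because
$|x|\bar\rho^{1/N}$ is nondecreasing in $|x|$, and this function differs from
$|x|^2/2$ by a periodic one. By uniqueness in Theorem \ref{polar}, the map is
$\nabla\Psi[\rho]$. This gives the two identities in (\ref{rad}), and shows that
$E[\rho]$ vanishes outside $B_R$.

We run the scheme (\ref{scheme}) from $f_*$, with $n$ large. For $t\le t_1$,
the functions $f_n$ are supported in $\{|\xi|\le4\}$. Set $R_j=1/8+5j/n$, which
is less than $1/5$ for all the steps involved. We claim that, for
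$t\le\min(j/n,t_1)$,
\begin{align*}
f_n(t,x,\xi)&=g(\xi)&&\text{if }|x|\ge R_j,\\
f_n(t,Ox,O\xi)&=f_n(t,x,\xi)&&\text{if $|x|<1/2$ and $O$ is orthogonal}.
\end{align*}
This is true for $j=0$. If it is true for $j$, then during the next step $E_n$
is a radial field that vanishes outside $B_{R_j+1/n}$. The particles travel at
most $4/n$ during that step. Those which end outside $B_{R_{j+1}}$ have thus
moved freely in the region where $f_n=g$, and the others have stayed in
$B_{1/2}$, where the dynamics commutes with $O$. The claim follows for $j+1$.

Let $x\in B_{1/4}$, $1\le|\xi|\le2$ and $x\cdot\xi\le0$. Then
$|x-t\xi|\ge s/\sqrt2$. The point $(y,\eta)=Z_n(0;t,x,\xi)$ satisfies
$|y-x+t\xi|\le Ft^2/2$ and $|\eta-\xi|\le Ft$. Hence $s/2\le|y|<1/2$ and
$|\eta|\le5/2$, so that $f_n(t,x,\xi)\ge a(|y|)g(\eta)\ge cs^\kappa$.
Integrating over these $\xi$ gives $\rho_n\ge cs^\kappa$. On the other hand,
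the particles that are in $B_{|x|}$ at time $t$ come from $B_{4s}$. By
(\ref{star}), their mass is at most $Cs^{N+\kappa}$.

As in Lemma \ref{unit}, a subsequence converges to a weak solution $f$, and
$\rho_n\to\rho$ uniformly. This proves (a) and (\ref{rad}). Differentiating
(\ref{rad}) gives the eigenvalues of $D^2\Psi$. This matrix is continuous away
from $(0,0)$, because $\rho$ and $\bar\rho$ are continuous and positive there,
and coincide at $x=0$ and on $|x|=1/4$. This proves (b).

The field $E$ is bounded, and Lipschitz in $x$ on each interval
$[\delta,t_1]$. For $t>0$, the backward characteristics are thus unique on
$]0,t]$ and extend to time $0$. The map $Z(0;t,\cdot)$ is the locally uniform
limit of $Z(\delta;t,\cdot)$ as $\delta\to0$, so it is continuous. Finally, the
radial formula shows that $E_n\to E$ uniformly. Therefore
$Z_n(\delta;t,z)\to Z(\delta;t,z)$ for each $\delta>0$, and then also for
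$\delta=0$ since the forces are bounded. Passing to the limit in
(\ref{scheme}) gives (c).
\fin

\begin{thebibliography}{99}

\bibitem{AC} L. Ambrosio and G. Crippa. Continuity equations and ODE flows with
non-smooth velocity. {\em Proc. Roy. Soc. Edinburgh Sect. A}, 144:1191--1244,
2014.

\bibitem{BEH} A. Baradat, L. Ertzbischoff and D. Han-Kwan. Multiphasic
formulation of Vlasov equations and applications. arXiv:2609.12659, 2026.

\bibitem{BD} C. Bardos and P. Degond. Global existence for the Vlasov-Poisson
equation in 3 space variables with small initial data. {\em Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire}, 2:101--118, 1985.

\bibitem{BR} J. Batt and G. Rein. Global classical solutions of the periodic
Vlasov-Poisson system in three dimensions. {\em C. R. Acad. Sci. Paris S\'er. I
Math.}, 313:411--416, 1991.

\bibitem{Br} Y. Brenier. Polar factorization and monotone rearrangement of
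vector-valued functions. {\em Comm. Pure Appl. Math.}, 44:375--417, 1991.

\bibitem{BL} Y. Brenier and G. Loeper. A geometric approximation to the Euler
equations: the Vlasov-Monge-Amp\`ere system. {\em Geom. Funct. Anal.},
14:1182--1218, 2004. Numbering as in arXiv:math/0504135.

\bibitem{Ca1} L. A. Caffarelli. Interior $W^{2,p}$ estimates for solutions of
the Monge-Amp\`ere equation. {\em Ann. of Math.}, 131:135--150, 1990.

\bibitem{Ca2} L. A. Caffarelli. The regularity of mappings with a convex
potential. {\em J. Amer. Math. Soc.}, 5:99--104, 1992.

\bibitem{Co} D. Cordero-Erausquin. Sur le transport de mesures p\'eriodiques.
{\em C. R. Acad. Sci. Paris S\'er. I Math.}, 329:199--202, 1999.

\bibitem{CDL} G. Crippa and C. De Lellis. Estimates and regularity results for
the DiPerna-Lions flow. {\em J. Reine Angew. Math.}, 616:15--46, 2008.

\bibitem{Gi} N. Gigli. On H\"older continuity-in-time of the optimal transport
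map towards measures along a curve. {\em Proc. Edinb. Math. Soc.},
54:401--409, 2011.

\bibitem{JW} H.-Y. Jian and X.-J. Wang. Continuity estimates for the
Monge-Amp\`ere equation. {\em SIAM J. Math. Anal.}, 39:608--626, 2007.

\bibitem{LN} W. Li and R. H. Nochetto. Quantitative stability and error
estimates for optimal transport plans. {\em IMA J. Numer. Anal.},
41:1941--1965, 2021.

\bibitem{LP} P.-L. Lions and B. Perthame. Propagation of moments and regularity
for the 3-dimensional Vlasov-Poisson system. {\em Invent. Math.},
105:415--430, 1991.

\bibitem{LL} S. Liu and T. Luo. Local well-posedness of free boundary problems
for the Euler-Monge-Amp\`ere equations. arXiv:2609.16717, 2026.

\bibitem{L1} G. Loeper. Quasi-neutral limit of the Euler-Poisson and
Euler-Monge-Amp\`ere systems. {\em Comm. Partial Differential Equations},
30:1141--1167, 2005.

\bibitem{L2} G. Loeper. A fully nonlinear version of the incompressible Euler
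equations: the semigeostrophic system. {\em SIAM J. Math. Anal.}, 38:795--823,
2006. Numbering as in arXiv:math/0504138.

\bibitem{MBNW} T. Manole, S. Balakrishnan, J. Niles-Weed and L. Wasserman.
Plugin estimation of smooth optimal transport maps. {\em Ann. Statist.},
52:966--998, 2024.

\bibitem{Mc} R. J. McCann. Polar factorization of maps on Riemannian manifolds.
{\em Geom. Funct. Anal.}, 11:589--608, 2001.

\bibitem{Pf} K. Pfaffelmoser. Global classical solutions of the Vlasov-Poisson
system in three dimensions for general initial data. {\em J. Differential
Equations}, 95:281--303, 1992.

\bibitem{TT} E. Tadmor and C. Tan. Critical threshold for global regularity of
Euler-Monge-Amp\`ere system with radial symmetry. arXiv:2108.00120, 2021.

\end{thebibliography}
\end{document}
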